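\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\width}{wd}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mf}{\mathfrak}
\newcommand{\red}{{\rm red}}
\newcommand{\aux}{{\rm aux}}
\newcommand{\rig}{{\rm rig}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
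\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[The limit of the crystalline substacks]{The Emerton--Gee stack is the limit of its crystalline substacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli stack of \'etale $(\varphi,\Gamma)$-modules of rank $n$ of a $p$-adic field is a formal thickening of an algebraic stack of finite type over $\F_p$. Assume that $p\nmid 2n$. We show that, subject to the necessary condition on the determinant, each thickening of finite order lies in the crystalline substack of every sufficiently wide regular Hodge type. In particular the crystalline substacks exhaust the whole stack, and the special fibers of crystalline deformation rings are scheme theoretically dense in the mod $p$ deformation space with fixed inertial determinant.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$. Emerton and Gee \cite{EG} construct a formal algebraic stack $\cX$ of \'etale $(\varphi,\Gamma)$-modules of rank $n$, whose versal rings are the lifting rings of the mod $p$ representations of $G_K$. For each Hodge type $\lambda$ it has a closed substack $\cX^\lambda$ whose versal rings are Kisin's crystalline lifting rings \cite{Kisin}. Modulo $p$ the stack $\cX^\lambda$ is algebraic, whereas $\cX$ remains an infinite thickening of its reduced substack $\cX_\red$. As $\cX^\lambda$ is defined by a flat closure, its points with values in rings in which $p$ is nilpotent are hard to recognize. This raises the question which families of $(\varphi,\Gamma)$-modules over such rings are crystalline at all, and whether $\cX$ can be recovered as a limit of the $\cX^\lambda$.

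The closest earlier results are density theorems. In characteristic zero, the crystalline points of all weights taken together are Zariski dense in every lifting ring. This is due to Colmez and Kisin \cite{Colmez,KisinGL2}, Chenevier \cite{Ch2} and Nakamura \cite{Na2} in increasing generality, and to B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP,BIP2} in general. In characteristic $p$, Bao \cite[\S 4.2]{Bao} proves a density result for the special fibers of crystalline lifting rings when $n=2$ and $K=\Q_p$, using the coherent cohomology of modular curves. Its global counterpart is the work of Bella\"iche and Khare \cite{BK} on Hecke algebras of modular forms modulo $p$.

These results concern complete local rings at closed points. Such statements do not control thickenings along $\cX_\red$, which has positive dimension. For instance, the subschemes $V(f(x)y,y^j)$ of $\Spf\F_p[x][[y]]$ with $f\neq 0$ are together dense in the completion at every closed point, but no finite union of them contains $V(y^2)$. In this note we answer the question above for every $K$ and $n$, provided that $p\nmid 2n$.

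We work over the ring of integers $\cO$ of a large finite extension of $\Q_p$, with uniformizer $\varpi$. A regular Hodge type $\lambda$ consists of integers $\lambda_{\sigma,1}>\dots>\lambda_{\sigma,n}$ for each embedding $\sigma$ of $K$. Its \emph{width} is
\[\width(\lambda)=\max_\sigma\,(\lambda_{\sigma,1}-\lambda_{\sigma,n}).\]
Up to twist there are only finitely many types of bounded width. The determinants of all crystalline representations of type $\lambda$ have the same restriction $\psi_\lambda$ to the inertia group, and we write $\cX^{\det\lambda}\supset\cX^\lambda$ for the closed substack defined by this condition on the determinant. Finally, $\cX[i]\subset\cX$ denotes the algebraic stack cut out by the $i$-th power of the ideal of $\cX_\red$.

\begin{theo}\label{main}
Let $n\geq 2$ and assume that $p\nmid 2n$. For every $i\geq 1$ there is a constant $c$ such that
\[\cX^\lambda\cap\cX[i]=\cX^{\det\lambda}\cap\cX[i]\]
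as closed substacks of $\cX$, for every regular Hodge type $\lambda$ with $\width(\lambda)\geq c$.
\end{theo}

Thus an \'etale $(\varphi,\Gamma)$-module over an $\cO$-algebra in which $p$ is nilpotent is a point of $\cX^\lambda$ for every sufficiently wide regular $\lambda$ allowed by its determinant. A single large gap between two weights, at a single embedding, is enough. The following corollaries hold under the same hypotheses.

\begin{cor}\label{exhaust}
Every $\cX[i]$ is contained in the scheme theoretic union of finitely many $\cX^\lambda$. Hence $\cX$ is the inductive limit of the finite unions of its crystalline substacks.
\end{cor}

\begin{cor}\label{rings}
Let $a\geq 1$, let $R$ be the lifting ring of an $n$-dimensional mod $p$ representation $\bar\rho$ of $G_K$, and let $R^\lambda$ be its crystalline quotient of regular type $\lambda$.

{\rm (i)} Let $R_0$ be the potentially semistable quotient of $R$ of a given Hodge type and inertial type, and let $\psi$ be its determinant on inertia. If $\psi_\lambda\equiv\psi \bmod\varpi^a$ and $\width(\lambda)$ exceeds a bound independent of $\bar\rho$, then $R\rightarrow R_0/\varpi^a$ factors through $R^\lambda$.

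{\rm (ii)} Let $R_\psi$ be the quotient of $R$ with a given inertial determinant $\psi$. For any set of regular types $\lambda$ of unbounded width with $\psi_\lambda\equiv\psi\bmod\varpi^a$, the map $R_\psi/\varpi^a\rightarrow\prod_\lambda R^\lambda/\varpi^a$ is injective.
\end{cor}

The proof uses the patched module of \cite{CEG}. Its faithfulness over $R$ was established in \cite{EP,BIP} by means of the infinite fern of Gouv\^ea, Mazur and Chenevier (cf. \cite{Ch1}). We need faithfulness after completing at a generic point of $\cX_\red$, which is a non-closed point of characteristic $p$. In order to run the fern argument there, we show that the infinitesimal neighborhoods of a crystalline component in the eigenvariety are detected by finitely generated modules which have finite level modulo every power of $p$. The passage to a single Hodge type comes from the Stone--Weierstrass theorem, applied to a generic orbit of $\GL_n(\cO_K)$ in a Grassmannian.

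\section{Notations}
Throughout, $n\geq 2$ and $p\nmid 2n$. Let $\pi$ be a uniformizer of $K$, let $k$ be its residue field and $q=\#k$. We view $k^\times$ as a subgroup of $\cO_K^\times$. The coefficient field $E$ is a finite extension of $\Q_p$ containing the images of all embeddings $\sigma$ of $K$. It has ring of integers $\cO$ and residue field $\F$. We fix one embedding $\sigma_0$. By class field theory we regard the restriction to inertia of a character of $G_K$ as a character of $\cO_K^\times$. Up to a sign convention, $\psi_\lambda$ is then the character $\prod_\sigma\sigma^{\lambda_{\sigma,1}+\dots+\lambda_{\sigma,n}}$.

Two classical facts will be used repeatedly. \emph{Chevalley's lemma} \cite[Lemma 7]{Chev} says that a decreasing sequence of ideals with zero intersection in a complete noetherian local ring is eventually contained in any given power of the maximal ideal. The \emph{Stone--Weierstrass theorem} \cite{Kap} says that a unital algebra of continuous functions from a compact space to a non-archimedean valued field is uniformly dense if it separates points.

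For $\bar\rho:G_K\rightarrow\GL_n(\F)$ let $R$ be the universal lifting ring, and let $R^\lambda$ be its reduced $\cO$-flat crystalline quotient of type $\lambda$. If $\bar\rho$ is defined over a finite extension of $\F$, we replace $\cO$ by the corresponding unramified extension. We call $\lambda$ \emph{compatible} with $\bar\rho$ if $\psi_\lambda$ lifts the restriction of $\det\bar\rho$ to inertia. For a character $\psi:\cO_K^\times\rightarrow\cO^\times$ lifting this restriction, $R_\psi$ is the quotient of $R$ classifying the lifts with determinant $\psi$ on inertia.

\begin{theo}[{\cite[Theorems 1.2.1, 4.8.12, 4.8.14, Propositions 3.6.3, 4.8.10]{EG}}]\label{EG}
The stack $\cX$ is a noetherian formal algebraic stack over $\Spf\cO$, and the morphisms $\Spf R\rightarrow\cX$ are versal. The stack $\cX_\red$ is of finite type over $\F$ and equidimensional of dimension $[K:\Q_p]n(n-1)/2$. The closed substack $\cX^\lambda$ pulls back to $\Spf R^\lambda$, and its reductions modulo $\varpi^a$ are algebraic stacks of finite type. The same holds for the potentially semistable substacks. If $\lambda$ is regular, the special fiber of $\cX^\lambda$ is equidimensional of the same dimension as $\cX_\red$.
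\end{theo}

The substack $\cX^{\det\lambda}$ is by definition the preimage under the determinant of the rank one crystalline substack with weights $(\sum_j\lambda_{\sigma,j})_\sigma$. It pulls back to $\Spf R_{\psi_\lambda}$ if $\lambda$ is compatible with $\bar\rho$, and to the empty set otherwise. We write $I\subset R$ for the ideal defined by $\cX_\red$.

We fix a smooth surjection $\Spf B\rightarrow\cX$ with $B$ a noetherian adic ring, and let $J\subset B$ be the ideal of $\cX_\red$. Let $\mf n\subset B$ be a maximal ideal and $\bar\rho$ the corresponding representation. Adding a choice of basis to the deformation over $\widehat B_{\mf n}$ gives a ring $C$ with maps
\begin{equation}\label{chart}
\widehat B_{\mf n}\longrightarrow C\longleftarrow R,
\end{equation}
which is a power series ring over both sides. The two ideals attached to a closed substack of $\cX$ generate the same ideal of $C$. Hence inclusions between closed substacks can be tested on the rings $R$, and $\cX[i]$ corresponds to $I^i$.

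\begin{theo}[{\cite[Theorem 1.5]{BIP}}]\label{normal}
The ring $R_\psi$ is $\cO$-flat, and $R_\psi$ and $R_\psi/\varpi$ are normal domains.
\end{theo}

In loc.\ cit.\ the whole determinant is fixed. As $p\nmid n$, twisting by unramified characters identifies $R_\psi$ with a power series ring in one variable over the ring considered there.

We will also twist by ramified characters. Put $\Lambda=\cO[[1+\pi\cO_K]]$, and regard characters of $1+\pi\cO_K$ as characters of $G_K$ that are trivial on $\pi$ and on $k^\times$. Fix $\psi$ as above. Since $p\nmid n$, every lift of $\bar\rho$ is uniquely the twist of a lift with inertial determinant $\psi$ by a character of this kind with trivial reduction. Hence
\begin{equation}\label{twist}
R=R'\hot_\cO\Lambda,
\end{equation}
where the subring $R'$ maps isomorphically onto $R_\psi$, and also onto $R_{\psi_\lambda}$ for every compatible $\lambda$.

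The character $\eta=\sigma_0^{q-1}$ of $1+\pi\cO_K$ is injective, and it is crystalline as a character of $G_K$. For $l\in\Z$ let $\lambda(l)$ be the Hodge type obtained from $\lambda$ by twisting with $\eta^l$. This twist is an automorphism of $R$ that fixes $R'$ pointwise. Therefore
\begin{equation}\label{samekernel}
\ker(R'\rightarrow R^\lambda)=\ker(R'\rightarrow R^{\lambda(l)})\qquad\text{for all }l\in\Z.
\end{equation}

We turn to the patched module. Put $G=\GL_n(K)$ and $H=\GL_n(\cO_K)$, and for $m\geq 1$ put
\[H_m=1+p^m{\rm M}_n(\cO_K),\qquad \mf a_m=\ker\bigl(\cO[[H]]\rightarrow(\cO/p^m)[H/H_m]\bigr).\]
Let $\xi=(\xi_{\sigma,1}\geq\dots\geq\xi_{\sigma,n})_\sigma$ be a dominant weight. We write $\cC_\xi$ for the space of matrix coefficients $H\rightarrow E$ of the irreducible algebraic representation of highest weight $\xi$, and $\omega_\xi$ for the restriction of its central character to $k^\times$. Let $V_\xi$ be an $H$-stable lattice in the dual representation, regarded as a right $\cO[[H]]$-module. A measure $\mu\in\cO[[H]]$ kills $V_\xi$ if and only if it vanishes on $\cC_\xi$. By Stone--Weierstrass, the sum of the $\cC_\xi$ is dense in the space of continuous functions on $H$.

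Regular Hodge types correspond bijectively to dominant weights by $\xi_{\sigma,j}=\lambda_{\sigma,j}-(n-j)$. Other normalizations change $\xi$ by duality and a fixed central shift, which has no effect below. Under this bijection, $\omega_\xi$ and $\psi_\lambda\bmod\varpi$ determine each other.

\begin{theo}[{\cite[Proposition 2.10, Lemmas 4.17, 4.18]{CEG}}]\label{patch}
Fix $\bar\rho$ and let $E$ be large enough. There are a reduced $\cO$-flat complete noetherian local $\cO$-algebra $R^\aux$, a local homomorphism
\[S=\cO[[t_1,\dots,t_g]]\longrightarrow R_\infty=R\hot_\cO R^\aux,\]
and an $R_\infty$-module $M\neq 0$ with a commuting continuous action of $G$, with the following properties.

{\rm (i)} The module $M$ is finitely generated and projective over $S[[H]]$. In particular $M(\xi)=V_\xi\otimes_{\cO[[H]]}M$ is finite free over $S$.

{\rm (ii)} If $\xi$ corresponds to $\lambda$, then the image of $R_\infty$ in the endomorphisms of $M(\xi)$ is a reduced quotient of $R_\infty^\lambda=R^\lambda\hot R^\aux$. If $M(\xi)\neq 0$, then $\dim R_\infty^\lambda=\dim S$, and the support of $M(\xi)$ is a union of irreducible components of $\Spec R_\infty^\lambda$.
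\end{theo}

The construction in \cite{CEG} requires a potentially diagonalizable lift of $\bar\rho$ of regular weight. Such a lift exists by \cite[Theorem 1.2.2]{EG}.

The space $\Pi=\Hom^{\rm cont}_\cO(M,E)$ with the supremum norm is a Banach space with dual $M[1/p]$, see \cite{ST}. The group $G$ acts on it by isometries, and $R_\infty$ acts by operators of norm at most $1$. Let $T\subset G$ be the diagonal torus and $T_0=T\cap H$, and let $N_0\subset H$ be the group of upper triangular unipotent matrices. We put
\[z={\rm diag}(p^{n-1},\dots,p,1),\qquad U=\sum_{u\in N_0/zN_0z^{-1}}uz.\]
The operator $U$ acts on $\Pi^{N_0}$ and commutes with $T_0$ and $R_\infty$.

Let $\widehat T$ be the rigid space of characters of $T$. Emerton's Jacquet module of the space of locally $R_\infty$-analytic vectors of $\Pi$ is dual to the space of sections of a coherent sheaf $\cM$ on $(\Spf R_\infty)^\rig\times\widehat T$. The support $\cE$ of $\cM$, with its reduced structure, is the patched eigenvariety of \cite[\S 3]{BHS}. See \cite[\S 4.1.2]{Ding1} for the version attached to the module of \cite{CEG}. By \cite[Proposition 3.2.12]{Em}, for $x\in\cE$ and $b\geq 1$ there is an embedding
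\begin{equation}\label{lift}
\Hom_E(\cM_x/\mf m_x^b\cM_x,E)\hookrightarrow\Pi^{N_0}.
\end{equation}
Its image consists of locally $\Q_p$-analytic vectors. It commutes with $R_\infty$ and $T_0$, and it carries the action of $z$ to $[N_0:zN_0z^{-1}]^{-1}U$.

A crystalline representation of regular type is called \emph{benign} if the eigenvalues $\varphi_1,\dots,\varphi_n$ of its linearized Frobenius satisfy $\varphi_a/\varphi_b\notin\{1,q\}$ for $a\neq b$, and if all of its $n!$ refinements are non-critical. Let $X_{\rm tri}\subset(\Spf R)^\rig\times\widehat T$ be the trianguline variety. We collect the known results about these spaces that we need. Tangent spaces are taken over $\bar\Q_p$.

\begin{theo}\label{fern}
Let $\lambda$ be regular, with corresponding weight $\xi$.

{\rm (i)} The characteristic polynomials of the linearized Frobenius are interpolated by a polynomial over $R^\lambda[1/p]$. The benign points are the closed points of a dense open subset of $\Spec R^\lambda[1/p]$.

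{\rm (ii)} If $\rho$ is benign, then $X_{\rm tri}$ is smooth at the $n!$ points given by the refinements of $\rho$. The images of the tangent spaces at these points span the tangent space of $\Spec R[1/p]$ at $\rho$.

{\rm (iii)} Up to translation by a fixed character of $T$, the space $\cE$ is a union of irreducible components of $X_{\rm tri}\times(\Spf R^\aux)^\rig$.

{\rm (iv)} Let $y$ be a closed point in the support of $M(\xi)[1/p]$ whose Galois representation is benign. Then the $n!$ points $x_w=(y,\delta_w)$ given by its refinements lie in $\cE$. One has $\delta_w|_{T_0}=\chi$ and $\delta_w(z)=\gamma\prod_a\varphi_{w(a)}^{e_a}$, where $\chi:T_0\rightarrow\cO^\times$, $\gamma\in E^\times$ and $e_a\in\Z$ depend only on $\xi$.
\end{theo}

For (i) see \cite[Theorem 2.5.5]{Kisin} and \cite{Ch2,Na2}. The smoothness in (ii) is \cite[Th\'eor\`eme 2.6]{BHS}. The statement on tangent spaces is due to Chenevier \cite{Ch1} for $K=\Q_p$ and to Nakamura \cite{Na1} in general; see also \cite{HMS}. Part (iii) is \cite[Th\'eor\`eme 3.21]{BHS}, in the form given in \cite[\S 4.1.2]{Ding1}. The characters in (iv) are those in the Jacquet module of the locally algebraic vectors of $\Pi[\mf m_y]$, which are determined in \cite[\S 4]{CEG}; see also \cite[\S 4]{Ding2}.

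\section{The limit of the crystalline substacks}

We first reduce Theorem \ref{main} to a statement at the generic points of $\cX_\red$.

\begin{lem}\label{basic}
{\rm (i)} The closed substack $\cX^{\det\lambda}\otimes\cO/\varpi^i$ depends only on $\psi_\lambda\bmod\varpi^i$, for which there are finitely many possibilities. Its underlying space is open and closed in that of $\cX$.

{\rm (ii)} For every $\bar\rho$, the ideal $I$ contains the maximal ideal $\mf m_\Lambda$ of the factor $\Lambda$ in \eqref{twist}.

{\rm (iii)} If $\bar\rho$ is a smooth point of $\cX_\red$, then $I$ is prime. It is the radical of the kernel of $R\rightarrow R^\lambda/\varpi$ for every regular $\lambda$ with $R^\lambda\neq 0$.
\end{lem}
\begin{proof}
The first assertion of (i) is clear on the rings $R$, and $\psi_\lambda\bmod\varpi^i$ is a character of the finite group $(\cO_K/p^i)^\times$. By increasing $\lambda_{\sigma_0,1}$ we see that every character $k^\times\rightarrow\F^\times$ is the reduction of some $\psi_\lambda$, with $\lambda$ regular and of arbitrarily large width. Hence the finitely many distinct substacks $\cX^{\det\lambda}\otimes\F$ are disjoint and cover the underlying space of $\cX$. This proves (i).

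If $\lambda$ is compatible with $\bar\rho$, it follows that an open neighborhood of $\bar\rho$ in the reduced stack $\cX_\red$ is contained in $\cX^{\det\lambda}\otimes\F$. As $R_{\psi_\lambda}/\varpi=R/\mf m_\Lambda R$, we get (ii).

In (iii) the ring $R/I$ is regular by \eqref{chart}. By Theorem \ref{EG}, the stack $\cX^\lambda\otimes\F$ is a nilpotent thickening of a union of irreducible components of $\cX_\red$. If $R^\lambda\neq 0$, this union contains the unique component through $\bar\rho$.
\end{proof}

The next lemma is a case of the comparison between symbolic and ordinary powers, compare \cite{Schenzel}.

\begin{lem}\label{symbolic}
Let $A$ be a noetherian flat $\cO/\varpi^i$-algebra such that $A/\varpi$ is normal and excellent, and let $\mf j\subset A$ be an ideal. There is an integer $j$ with the following property: if the image of $f\in A$ lies in $\mf p^jA_{\mf p}$ for every prime $\mf p$ minimal over $\mf j$, then $f\in\mf j^i$.
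\end{lem}
\begin{proof}
Choose a primary decomposition of $\mf j^i$. It is enough to find $j$ such that $f$ lies in one given primary component. Let $\mf r$ be the radical of this component, and choose $s$ such that the component contains $\mf r^s$.

The completion $\widehat A$ of $A_{\mf r}$ is flat over $\cO/\varpi^i$, and $\widehat A/\varpi$ is a normal local ring, hence a domain. Thus $\varpi\widehat A$ is the only associated prime of $\widehat A$. Choose a prime $\mf p\subset\mf r$ minimal over $\mf j$, and a prime $\widehat{\mf p}$ of $\widehat A$ above it. Then $\widehat A$ injects into its localization at $\widehat{\mf p}$, so the symbolic powers $\widehat{\mf p}^{(j)}$ have zero intersection. By Chevalley's lemma, $\widehat{\mf p}^{(j)}\subset\mf r^s\widehat A$ for large $j$. For such $j$ the image of $f$ lies in $\mf r^sA_{\mf r}$, and therefore $f$ lies in the primary component.
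\end{proof}

\begin{theo}\label{generic}
Let $\bar\rho$ be a smooth $\F$-point of $\cX_\red$, and let $E$ be large enough for Theorem \ref{patch}. For every $j\geq 1$ there is a constant $c$ with the following property. If $\lambda$ is regular, compatible with $\bar\rho$ and of width at least $c$, then the kernel of $R_{\psi_\lambda}\rightarrow R^\lambda$ maps to zero in the localization of $R_{\psi_\lambda}/I^j$ at the prime ideal $I$.
\end{theo}

The proof occupies section 4. Here we deduce the results of the introduction from it.

\begin{proof}[Proof of Theorem \ref{main}]
We may enlarge $E$. Indeed, inclusions of closed substacks descend along finite flat extensions of $\cO$, and the base change of $\cX[i]$ lies in a thickening of finite order of the new reduced substack. We can therefore choose a smooth $\F$-point on every irreducible component of $\cX_\red$ and assume that Theorem \ref{generic} applies to each of them.

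By Lemma \ref{basic}(i) we may restrict to those $\lambda$ for which $\cX^{\det\lambda}\otimes\cO/\varpi^i$ equals a fixed substack $\cY$. Let $A$ be the quotient of $B$ defined by $\cY$, and let $\mf k_\lambda\subset A$ be the ideal defined by $\cX^\lambda$. As $\varpi^i$ vanishes on $\cX[i]$, we have to show that $\mf k_\lambda\subset J^iA$ if $\width(\lambda)$ is large.

By Theorem \ref{normal} and \eqref{chart}, the ring $A$ is flat over $\cO/\varpi^i$ and $A/\varpi$ is normal. The ring $A/\varpi$ is a quotient of a power series ring over a polynomial ring over $\F$, so it is excellent. Let $j$ be given by Lemma \ref{symbolic} for the ideal $JA$. Let $c$ be the maximum of the constants that Theorem \ref{generic} attaches to $j$ and the chosen points, and assume that $\width(\lambda)\geq c$.

Consider the coherent ideal sheaf defined by $\cX^\lambda$ on the algebraic stack $\cY\cap\cX[j]$. By Lemma \ref{basic}(i), every irreducible component $Z$ of this stack is a component of $\cX_\red$. Let $\bar\rho$ be the chosen point on $Z$. The ideal sheaf pulls back to the image of $\ker(R_{\psi_\lambda}\rightarrow R^\lambda)$ in $R_{\psi_\lambda}/(\varpi^i,I^j)$. By Theorem \ref{generic}, this module is not supported on all of $\Spec R/I$. Hence the support of the ideal sheaf does not contain $Z$.

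The ideal sheaf therefore vanishes at all generic points. This means that $\mf k_\lambda A_{\mf p}\subset J^jA_{\mf p}$ for every prime $\mf p$ minimal over $JA$. Now Lemma \ref{symbolic} gives $\mf k_\lambda\subset J^iA$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exhaust}]
Let $c$ be the constant of Theorem \ref{main} for $i$. For each character $k^\times\rightarrow\F^\times$ choose a regular $\lambda$ of width at least $c$ such that $\psi_\lambda$ lifts it. Let $\mf d_L\subset\Lambda$ be the intersection of the kernels of $\eta^0,\dots,\eta^L$. As $\eta$ is injective, Stone--Weierstrass shows that $\bigcap_L\mf d_L=0$. So we can fix $L$ with $\mf d_L\subset\mf m_\Lambda^i$.

We claim that $\cX[i]$ lies in the union of the $\cX^{\lambda(l)}$, for the chosen $\lambda$ and $0\leq l\leq L$. Given $\bar\rho$, take the chosen $\lambda$ that is compatible with it, and use \eqref{twist} with $\psi=\psi_\lambda$. Put $\mf k=\ker(R'\rightarrow R^\lambda)$. As $R'/\mf k$ is $\cO$-flat, the map
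\[(R'/\mf k)\otimes_\cO\Lambda/\mf d_L\longrightarrow\prod_{l=0}^L R'/\mf k=\prod_{l=0}^LR^{\lambda(l)}\]
is injective. The ideal of the union in $R$ is therefore contained in $\mf kR+\mf d_LR$.

By Lemma \ref{basic}(ii) we have $\mf d_L\subset I^i$. The same lemma shows that the isomorphism $R'\cong R_{\psi_\lambda}$ identifies $I\cap R'$ with the image of $I$. Hence Theorem \ref{main} gives $\mf k\subset(I\cap R')^i\subset I^i$, and the claim follows. The last assertion holds because $\cX$ is the inductive limit of the $\cX[i]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rings}]
(i) The reduction modulo $\varpi^a$ of the potentially semistable substack is an algebraic stack of finite type, so it lies in some $\cX[i]$. It also lies in $\cX^{\det\lambda}$, as one sees on the rings $R$. By Theorem \ref{main} it lies in $\cX^\lambda$ once $\width(\lambda)$ is large.

(ii) By Theorem \ref{main}, an element of the kernel lies in the image of $I^i$ for every $i$. It vanishes by Krull's intersection theorem.
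\end{proof}

\begin{rem}
Regularity cannot be dropped from Theorem \ref{main}: for irregular $\lambda$ the special fiber of $\cX^\lambda$ has smaller dimension than $\cX_\red$. The proof gives no explicit value of $c$. The hypothesis $p\nmid 2n$ is used in Theorem \ref{patch} and in the twisting arguments, and we make no claim for the remaining primes.
\end{rem}

\section{Proof of Theorem \ref{generic}}
We fix $\bar\rho$ as in the theorem, a decomposition \eqref{twist} and a patched module $M$. The modules $M/\mf a_mM$ are finite free over $S/p^m$, and we put
\[\mf b_m=\Ann_{R_\infty}(M/\mf a_mM).\]
We first show that the kernel of $R'\rightarrow R^\lambda$ lies in $\mf b_m$ if $\lambda$ is wide enough. Afterwards we show that $\mf b_m\cap R'$ tends to zero at the prime $I\cap R'$. Let $\theta$ denote the function $\sigma_0(\det)^{q-1}$ on $H$.

\begin{lem}\label{weierstrass}
For every $m\geq 1$ there is an integer $d$ with the following property. Let $\xi$ be a dominant weight with $\xi_{\sigma,j}-\xi_{\sigma,j+1}\geq d$ for some $\sigma$ and some $j<n$. Let $\mu\in\cO[[H]]$ satisfy $\zeta\mu=\omega_\xi(\zeta)\mu$ for all scalar matrices $\zeta\in k^\times$. If $\mu$ vanishes on $\theta^l\cC_\xi$ for all $l\geq 0$, then $\mu\in\mf a_m$.
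\end{lem}
\begin{proof}
Let $Y$ be an $n\times n$ matrix of indeterminates. Let $\cO'$ be the completion of the discrete valuation ring $\cO[Y]_{(\varpi)}$, and let $E'$ be its fraction field. For a subset $D\subset\{1,\dots,n\}$ with $j$ elements and $h\in H$, let $\Delta_{\sigma,D}(h)$ be the minor of $\sigma(h)Y$ formed with the rows in $D$ and the first $j$ columns. We write $\Delta_{\sigma,j}$ if $D=\{1,\dots,j\}$. The entries of $\sigma(h)Y$ are algebraically independent modulo $\varpi$, so all these functions take values in $\cO'^\times$. Modulo $p^m$ they are constant on the cosets of $H_m$.

Fix $\sigma$ and $j<n$, and put $u_D=\Delta_{\sigma,D}/\Delta_{\sigma,j}$ for $\#D=j$. The $u_D$ and $\theta$ are continuous functions on $H/k^\times$, and they separate points. Indeed, if all $u_D$ agree at $h$ and $h'$, then $\sigma(h^{-1}h')$ fixes the span of the first $j$ columns of $Y$. This span is a generic point of the Grassmannian over $E$, so $h^{-1}h'$ is a scalar $\zeta$. If moreover $\theta(h)=\theta(h')$, then $\zeta^{n(q-1)}=1$. As $p\nmid n$, this forces $\zeta\in k^\times$.

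By Stone--Weierstrass, the characteristic function of each coset of $k^\times H_m$ differs from a polynomial over $E'$ in $\theta$ and the $u_D$ by a function with values in $p^m\cO'$. Let $d$ bound the degrees of these polynomials, for all of the finitely many cosets and pairs $(\sigma,j)$.

Now let $\xi$, $(\sigma,j)$ and $\mu$ be as in the statement. With the convention $\xi_{\tau,n+1}=0$, put
\[s=\prod_\tau\prod_{a=1}^n\Delta_{\tau,a}^{\,\xi_{\tau,a}-\xi_{\tau,a+1}}:H\longrightarrow\cO'^\times,\]
where $\tau$ runs through the embeddings of $K$. This function lies in $\cC_\xi\otimes E'$: it is a matrix coefficient of the translate by $Y$ of a vector of highest weight $\xi$ in a tensor product of exterior powers and powers of the determinant. The same is true if we replace some factors $\Delta_{\sigma,j}$ by other minors $\Delta_{\sigma,D}$ of the same size. Thus $\mu$ vanishes on the product of $s$ with any polynomial of degree at most $d$ in $\theta$ and the $u_D$. It follows that
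\[\int_{hk^\times H_m}s\,d\mu\in p^m\cO'\qquad\text{for all }h\in H.\]
We have $s(\zeta h)=\omega_\xi(\zeta)s(h)$ for $\zeta\in k^\times$. By the hypothesis on $\mu$, the $q-1$ cosets of $H_m$ in $hk^\times H_m$ therefore contribute equally to this integral. So the integral is congruent to $(q-1)s(h)\mu(hH_m)$ modulo $p^m$. Hence $\mu(hH_m)\in p^m\cO$ for all $h$.
\end{proof}

\begin{prop}\label{wide}
For every $m\geq 1$ there is a constant $c$ such that $\ker(R'\rightarrow R^\lambda)\subset\mf b_m$ for all regular $\lambda$ that are compatible with $\bar\rho$ and of width at least $c$.
\end{prop}
\begin{proof}
Write $M$ as a direct summand of a finite free $S[[H]]$-module. An endomorphism $f$ of $M$, extended by zero, is then given by right multiplication with a matrix over $S[[H]]$. Expand the entries as power series in $t_1,\dots,t_g$, and call the resulting elements of $\cO[[H]]$ the coefficients of $f$. Then $f$ induces zero on $M(\xi)$ if and only if all its coefficients vanish on $\cC_\xi$. In particular, a non-zero endomorphism is non-zero on some $M(\xi)$.

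Apply this to the projector onto the $\omega$-eigenspace of $k^\times$ in $M$. If this eigenspace is non-zero, then $M(\xi)\neq 0$ for some $\xi$ with $\omega_\xi=\omega$. The corresponding Hodge type is compatible with $\bar\rho$ by Theorem \ref{patch}(ii), and this determines $\omega$. Hence $k^\times$ acts on $M$ through a single character $\omega$, and $\omega=\omega_\xi$ whenever $\xi$ corresponds to a compatible type. In particular every coefficient $\mu$ of an endomorphism of $M$ satisfies $\zeta\mu=\omega(\zeta)\mu$.

Now let $f\in\ker(R'\rightarrow R^\lambda)$, and let $\xi$ correspond to $\lambda$. By \eqref{samekernel} and Theorem \ref{patch}(ii), the coefficients of $f$ vanish on $\theta^l\cC_\xi$ for all $l\in\Z$. If $\width(\lambda)\geq(n-1)(d+1)$, with $d$ as in Lemma \ref{weierstrass}, they all lie in $\mf a_m$. Then $fM\subset\mf a_mM$.
\end{proof}

We say that an $R_\infty$-module $Q$ is \emph{bounded} if it is finitely generated and if, for every $i$, the quotient $Q/p^iQ$ is killed by some $\mf b_m$. Our next aim is to construct bounded modules from vectors of finite slope.

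Choose a $\Z_p$-basis of $\cO_K$. It gives coordinates on ${\rm M}_n(\cO_K)$. Let $v\in\Pi$ and $r\geq 1$. If
\[(1+p^rX)v=\sum_\alpha X^\alpha v_\alpha\qquad(X\in{\rm M}_n(\cO_K))\]
in these coordinates, with $v_\alpha\in\Pi$ tending to zero, we put $\|v\|_r=\sup_\alpha\|v_\alpha\|$. Otherwise we put $\|v\|_r=\infty$. In the first case $\|v\|_{r+1}=\sup_\alpha|p|^{|\alpha|}\|v_\alpha\|$. These norms are invariant under $H$ and are not increased by $R_\infty$. A locally analytic vector has $\|v\|_r<\infty$ for large $r$.

Let $\chi:T_0\rightarrow\cO^\times$ be a continuous character, and let $\mf c$ be the kernel of the induced map $\cO[[T_0]]\rightarrow\cO$. Let $P$ be a polynomial with coefficients in $S[1/p]$ and constant term $1$. We consider the $R_\infty$-submodules
\[W(b,r)=\{v\in\Pi^{N_0}\mid \|v\|_r<\infty,\ \mf c^bv=0,\ P(U)^bv=0\}.\]
They increase with $b$ and $r$. The following lemma rests on the familiar fact that $U$ improves the radius of analyticity.

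\begin{lem}\label{estimate}
If $r$ is large enough in terms of $\chi$ and $b$, then there is a constant $C$ such that $\|v\|_r\leq C\|v\|$ for all $v\in W(b,r)$.
\end{lem}
\begin{proof}
Define $\|v\|^-_s\leq\|v\|_s$ in the same way as $\|v\|_s$, using only strictly lower triangular $X$. It is invariant under $T_0$. We claim that for large $s$
\begin{equation}\label{lower}
\|v\|_s=\|v\|_s^-\qquad\text{if $v$ is fixed by $N_0\cap H_s$ and killed by $\mf c^b$.}
\end{equation}
Let $A$ be the quotient of $\cO[[T_0]]/\mf c^b$ by its torsion. It is finite over $\cO$ and hence a quotient of $\cO[T_0]$. So its action on the vectors killed by $\mf c^b$ does not increase $\|\cdot\|^-_s$. The homomorphism $T_0\rightarrow A^\times$ is locally analytic. For large $s$ and diagonal $X^0$, the image of $1+p^sX^0$ is therefore a power series in $X^0$ whose coefficients lie in $A$ and tend to zero. Now write
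\[1+p^sX=(1+p^sX^-)(1+p^sX^0)(1+p^sX^+)\]
with $X^-$ strictly lower triangular, $X^0$ diagonal and $X^+$ strictly upper triangular. The coordinates of $X^-$ and $X^0$ are restricted power series over $\Z_p$ in the coordinates of $X$, and the last factor fixes $v$. Substituting these series gives \eqref{lower}.

Let $r\geq n$ be such that \eqref{lower} holds for $s=r-1$, and let $v\in\Pi^{N_0}$ be killed by $\mf c^b$. Then $zv$ is killed by $\mf c^b$ and fixed by $zN_0z^{-1}\supset N_0\cap H_{r-1}$. For strictly lower triangular $X$, the matrix $z^{-1}Xz$ is obtained by multiplying the entries of $X$ by positive powers of $p$. Hence
\[\|Uv\|_{r-1}\leq\|zv\|_{r-1}=\|zv\|_{r-1}^-\leq\|v\|_r^-\leq\|v\|_r.\]
By iteration, $\|U^lv\|_{r-1}\leq\|v\|_r$ for all $l\geq 1$. If $v\in W(b,r)$, then $v=(1-P(U)^b)v$, and the polynomial $1-P^b$ has no constant term. We obtain a constant $C_1$ such that
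\begin{equation}\label{gain}
\|v\|_{r-1}\leq C_1\|v\|_r\qquad\text{for all }v\in W(b,r).
\end{equation}

Choose $e\geq 1$ with $|p|^eC_1<1$. For $v\in W(b,r)$ write $F(X)=(1+p^{r-1}X)v=\sum X^\alpha v_\alpha$. All values of $F$ have norm $\|v\|$. The $\alpha$-th finite difference of $F$ at $0$ with step $p^e$, divided by $\alpha!\,p^{e|\alpha|}$, equals
\[v_\alpha+\sum_{\beta\geq\alpha,\ \beta\neq\alpha}n_{\alpha\beta}\,p^{e(|\beta|-|\alpha|)}v_\beta,\]
where the integers $n_{\alpha\beta}$ are products of Stirling numbers. Hence there is a constant $C$, independent of $v$, with
\[\|v_\alpha\|\leq\max\bigl(C\|v\|,\ |p|^e\|v\|_{r-1}\bigr)\qquad\text{for }|\alpha|<e.\]
For $|\alpha|\geq e$ we have $|p|^{|\alpha|}\|v_\alpha\|\leq|p|^e\|v\|_{r-1}$. Together with \eqref{gain} this gives
\[\|v\|_r\leq\max\bigl(C\|v\|,\ |p|^eC_1\|v\|_r\bigr).\]
The lemma follows, because $\|v\|_r$ is finite and $|p|^eC_1<1$.
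\end{proof}

\begin{lem}\label{bounded}
Let $W=W(b,r)$ with $r$ as in Lemma \ref{estimate}, and let $W^\perp\subset M$ be the common kernel of the elements of $W$. Then $Q=M/W^\perp$ is a bounded $R_\infty$-module with the same annihilator as $W$.
\end{lem}
\begin{proof}
The statement about annihilators is clear. Let $v\in W$ with $\|v\|\leq 1$. For $m\geq r$ and $h\in H_m$, Lemma \ref{estimate} gives $\|hv-v\|\leq C|p|^{m-r}$. Given $i$, we can therefore find $m$ such that $v(\mf a_mM)\subset p^i\cO$ for all such $v$.

The module $Q$ is compact and $\cO$-torsion free, hence a product of copies of $\cO$. By the Hahn--Banach theorem, the continuous linear forms $Q\rightarrow\cO$ form the unit ball of the closure of $W$ in $\Pi$. So they all send the image of $\mf a_mM$ to $p^i\cO$, and this image lies in $p^iQ$. Thus $Q/p^iQ$ is a quotient of $M/\mf a_mM$. In particular it is killed by $\mf b_m$ and finitely generated over $S$. By Nakayama's lemma for compact modules, $Q$ is finitely generated over $S$.
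\end{proof}

\begin{prop}\label{firstorder}
Let $\mf q$ be a minimal prime in the support of some $M(\xi)$. Then there is a bounded $R_\infty$-module $Q$ whose annihilator is contained in the symbolic square $\mf q^{(2)}$.
\end{prop}
\begin{proof}
As $M(\xi)$ is finite free over $S$, the domain $R_\infty/\mf q$ is a finite extension of $S$. Put $Z=\Spec(R_\infty/\mf q)[1/p]$. By Theorem \ref{fern}(i) we have a characteristic polynomial of Frobenius over $Z$. Its constant term vanishes at no closed point and hence is a unit. Let $\varphi_1,\dots,\varphi_n$ be its roots in its splitting algebra. With the notation of Theorem \ref{fern}(iv), the elements
\[\alpha_w=[N_0:zN_0z^{-1}]\,\gamma\prod_a\varphi_{w(a)}^{e_a}\]
are units in a finite $S[1/p]$-algebra, so their inverses are integral over $S[1/p]$. Hence there is a polynomial $P$ over $S[1/p]$ with constant term $1$ that vanishes at all $\alpha_w$.

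We use this $P$ and the character $\chi$ of Theorem \ref{fern}(iv). Choose a strictly increasing sequence $r_b$ such that Lemma \ref{estimate} applies to $W_b=W(b,r_b)$. Every $W(b,r)$ is contained in some $W_{b'}$. By Lemma \ref{bounded}, it suffices to show that $\Ann(W_b)\subset\mf q^{(2)}$ for some $b$.

Call a closed point $y\in Z$ \emph{good} if its Galois representation is benign and its image in $\Spec R^\aux[1/p]$ is a regular point. The ring $R^\lambda_\infty$ is flat over $R^\lambda$ and over $R^\aux$, so its minimal prime $\mf q$ lies over minimal primes of both rings. By Theorem \ref{fern}(i), and as $R^\aux$ is reduced, all closed points in a dense open subset of $Z$ are good. Write $\mf m_y$ for the maximal ideal of $R_\infty[1/p]$ at $y$. We claim that
\begin{equation}\label{pointwise}
\text{for every good $y$ there is an integer $b$ with }\Ann(W_b)\subset\mf m_y^2.
\end{equation}

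Let $x=x_w$ be one of the points of Theorem \ref{fern}(iv) above $y$. In the complete local ring of $(\Spf R_\infty)^\rig\times\widehat T$ at $x$, the annihilators of the modules $\cM_x/\mf m_x^b\cM_x$ decrease to the annihilator of the completed stalk of $\cM$. The latter lies in the ideal of $\cE$. By Chevalley's lemma, for large $b$ the annihilator of $\cM_x/\mf m_x^b\cM_x$ therefore maps into the square of the maximal ideal of $\widehat\cO_{\cE,x}$.

The ideal $\mf c$ and the function corresponding to $P(U)$ vanish at $x$. So the finite dimensional image of \eqref{lift} lies in $W(b,r)$ for some $r$. Consequently, for large $b'$, every $f\in\Ann(W_{b'})$ vanishes at $y$, and its differential vanishes on the image of the tangent space $T_{x_w}\cE$ for all $w$. By Theorem \ref{fern}(ii) the space $X_{\rm tri}\times(\Spf R^\aux)^\rig$ is smooth at $x_w$, so by (iii) it agrees with $\cE$ near $x_w$. Using (ii) again, the images of the $T_{x_w}\cE$ span the tangent space of $\Spec R_\infty[1/p]$ at $y$. This proves \eqref{pointwise}.

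Suppose now that for every $b$ there is an element $f_b\in\Ann(W_b)$ outside $\mf q^{(2)}$. Then $f_b\notin\mf m_y^2$ for all closed points $y$ in a dense open subset $Z_b\subset Z$. This is clear if $f_b\notin\mf q$. If $f_b\in\mf q$, it defines a section of $\mf q/\mf q^2$ that is non-zero at the generic point of $Z$, and hence in all fibers over a dense open subset. At the regular points $y$ of $Z$ these fibers inject into $\mf m_y/\mf m_y^2$.

It remains to find a good point in $\bigcap_bZ_b$, as this contradicts \eqref{pointwise}. We have to avoid countably many proper closed subsets of $Z$. Each of them lies over the zero locus of a non-zero element of $S$. The zeros of such an element form a nowhere dense subset of $(\varpi\cO)^g$. By Baire's theorem there is an $\cO$-point of $S$ outside all these zero loci, and any point of $Z$ above it will do.
\end{proof}

We now pass to a point of characteristic $p$. The module $M/\mf a_1M$ is non-zero by Nakayama's lemma, and it is finite free over $S/p$. So we can choose a prime $\mf P\subset R_\infty$ in its support that lies over $\varpi S$. Let $\widehat R$ be the completion of the local ring of $R_\infty$ at $\mf P$, and put
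\[\mf f=\bigcap_m\mf b_m\widehat R.\]

\begin{prop}\label{faithful}
We have $\mf P\cap R=I$, and $\mf f$ is contained in a minimal prime ideal of $\widehat R$.
\end{prop}
\begin{proof}
The ideal $\mf f$ is the annihilator of the non-zero module
\[\widehat M=\varprojlim_m\,(M/\mf a_mM)\otimes_{R_\infty}\widehat R.\]
Let $\widehat S$ be the completion of the discrete valuation ring $S_{(\varpi)}$, and put $\widehat S[[H]]=\varprojlim_m(\widehat S/p^m)[H/H_m]$. The module $(M/\mf a_mM)\otimes_S\widehat S$ has finite length over $\widehat S$. It is the direct sum of its localizations at primes of $R_\infty$ above $\varpi S$, and the summand at $\mf P$ is $(M/\mf a_mM)\otimes_{R_\infty}\widehat R$. Hence $\widehat M$ is a direct summand of $\widehat S[[H]]\otimes_{S[[H]]}M$, and so it is finite projective over $\widehat S[[H]]$. Moreover
\[(V_\xi\otimes_\cO\widehat S)\otimes_{\widehat S[[H]]}\widehat M=M(\xi)\otimes_{R_\infty}\widehat R,\]
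because both sides are $p$-adically complete and they agree modulo every power of $p$.

Represent an endomorphism of $\widehat M$ by a matrix over $\widehat S[[H]]$, as in the proof of Proposition \ref{wide}. If it kills all the modules just displayed, its entries are measures that vanish on all $\cC_\xi$, and so they are zero. We conclude that
\begin{equation}\label{classical}
\mf f=\bigcap_\xi\Ann(M(\xi))\widehat R.
\end{equation}

In particular $\mf P$ lies in the support of some $M(\xi)$. Let $\lambda$ be the corresponding Hodge type. As $R_\infty/\mf P$ is a finite extension of $S/\varpi$, Theorem \ref{patch}(ii) shows that $\mf P$ is a minimal prime of $R_\infty^\lambda/\varpi$. By flatness it lies over a minimal prime of $R^\lambda/\varpi$. Lemma \ref{basic}(iii) now gives $\mf P\cap R=I$.

The ideals $\Ann(M(\xi))$ are radical and $R_\infty$ is excellent, so the ideals on the right of \eqref{classical} are radical. Hence $\widehat R/\mf f$ is reduced, and the primes that are minimal over one of these ideals are dense in its spectrum. The regular locus of $\widehat R/\mf f$ is open and non-empty, so it contains such a prime $\mf Q$. By flatness, $\mf q=\mf Q\cap R_\infty$ is a minimal prime in the support of some $M(\xi)$.

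Let $Q$ be the bounded module given by Proposition \ref{firstorder} for $\mf q$. The ideal $\mf f$ kills $(Q/p^iQ)\otimes_{R_\infty}\widehat R$ for every $i$. As $Q\otimes_{R_\infty}\widehat R$ is finitely generated and $p$ lies in the maximal ideal of $\widehat R$, it follows that $\mf f$ kills $Q\otimes_{R_\infty}\widehat R$. Thus $\mf f\subset\Ann(Q)\widehat R$, and therefore
\[\mf f\widehat R_{\mf Q}\subset\mf Q^2\widehat R_{\mf Q}.\]
So the local ring $\widehat R_{\mf Q}$ has the same embedding dimension as its regular quotient $(\widehat R/\mf f)_{\mf Q}$. It is then itself regular, of the same dimension as this quotient, and hence $\mf f\widehat R_{\mf Q}=0$. Thus $\mf f$ lies in the minimal prime contained in $\mf Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Put $\mf p=I\cap R'=\mf P\cap R'$, and let $\widehat R'$ be the completion of $R'_{\mf p}$. It is a domain, because $R'$ is excellent and, by Theorem \ref{normal}, normal. The ring $R_\infty=R'\hot\Lambda\hot R^\aux$ is flat over $R'$, so $\widehat R'\rightarrow\widehat R$ is faithfully flat. Every minimal prime of $\widehat R$ therefore meets $\widehat R'$ in zero.

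By Proposition \ref{faithful}, the decreasing ideals $\mf b_m\widehat R\cap\widehat R'$ have zero intersection. By Chevalley's lemma there is an integer $m$ such that $\mf b_m\cap R'$ maps into $\mf p^j\widehat R'$, and hence into $\mf p^jR'_{\mf p}$.

Let $c$ be the constant of Proposition \ref{wide} for this $m$. If $\lambda$ is regular, compatible with $\bar\rho$ and of width at least $c$, then the kernel of $R'\rightarrow R^\lambda$ maps into $\mf p^jR'_{\mf p}$. By Lemma \ref{basic}(ii), the isomorphism $R'\cong R_{\psi_\lambda}$ carries $\mf p$ onto the image of $I$. This proves the theorem.
\end{proof}

\end{document}
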